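# “The Rest Is Silence”: A Square-Root Law for Removing Microstructure Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Methods for high-frequency data are usually designed for noise-free prices and then rebuilt, one at a time, for noisy prices. We show that the noise can instead be removed from the data. We consider multivariate stochastic volatility models with leverage, long memory, volatility jumps and finite-activity price jumps. A single randomized transformation turns $n$ noisy observations into values distributed as the efficient price on a grid of mesh $1/N$, up to a total variation error $O((N/\sqrt n)^{1/6})$. The noise may be non-Gaussian, price-dependent and of unknown law. Conversely, for continuous prices and Gaussian noise, the noise-free sample reproduces the noisy one when $N/\sqrt n\to\infty$. Both thresholds are sharp. Hence noise-free tests and stable central limit theorems remain valid under noise with unchanged formulas, and attainable rates in the two settings differ exactly by the substitution $N=\sqrt n$.

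**Keywords:** microstructure noise, Le Cam deficiency, stochastic volatility matrix, nonlinear functionals, stable convergence, Bernoulli factory.

## 1. Introduction

Much of high-frequency statistics has been developed twice. A procedure is first analyzed for exact observations of a price $X$. A second theory is then built for the observations
$$Y_i=X_{i/n}+\varepsilon_i,\qquad i=0,\dots,n. \tag{1.1}$$
For nonlinear functionals $\int g(c_t)\,dt$ of the volatility matrix, the first theory is due to Jacod and Rosenbaum [12] and the second to Chen [5]. The second required new bias terms and new tuning ranges, and it left long-memory volatility open.

The outcome of such work follows a familiar pattern. The rate $n^{-1/2}$ becomes $n^{-1/4}$ [10, 11, 5]. For the leverage effect, $n^{-1/4}$ becomes $n^{-1/8}$ [24]. Nonparametric exponents are halved as well [19]. Noisy data behave as if they were $\sqrt n$ exact observations.

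We prove that this holds for the data themselves, whatever the statistical question. Let $\mathcal N_n$ be the experiment (1.1), let $\mathcal C_N$ be the experiment that observes $X$ at the times $j/N$, and let $\delta$ be Le Cam's deficiency. For continuous prices and Gaussian noise,
$$\delta(\mathcal N_n,\mathcal C_N)\to0\iff \frac N{\sqrt n}\to0,\qquad\quad \delta(\mathcal C_N,\mathcal N_n)\to0\iff \frac N{\sqrt n}\to\infty. \tag{1.2}$$
The removal of noise also holds with finite-activity price jumps and unknown noise. It holds jointly with a fine record of the latent path. It therefore applies to random targets, such as $\int g(c_t)\,dt$, and to stable convergence.

The closest earlier result is that of Reiß [22], who proved that (1.1) is asymptotically equivalent to a Gaussian shift. He assumed Gaussian noise and deterministic volatility with Hölder exponent above about $0.81$. In that setting noisy and exact data can be compared through white noise models; see also [4]. Mykland and Zhang [20] use contiguity to approximate pre-averaged data, but the resulting returns have a moving-average structure and estimators must be adjusted. Clinet and Potiron [6] reuse noise-free estimators when the noise is a parametric function of observed covariates. We know of no earlier comparison such as (1.2) for stochastic volatility.

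Our construction treats a local average of $Y$ as a Brownian bridge midpoint with too little variance, and adds the variance that is missing. Three difficulties arise.

- *The missing variance is unknown.* An estimate of it would leave errors that accumulate over the $N$ outputs. We simulate the missing Gaussian variable exactly, using a Bernoulli factory [14, 21] and the Poisson device of [3]. Rejection sampling is used for other statistical reductions in [18].
- *Exact simulation consumes a random amount of data.* Reserving enough for the worst case at every grid point would lose a diverging factor. We share the data through a queue.
- *Volatility depends on the price.* We need a total variation comparison with an Euler scheme that also carries the observations. Konakov, Mammen and Woerner [15] compare such schemes on a coarser grid. Our proof iterates the coefficient freezing of Fournier and Printems [8].

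Section 2 gives the model and Section 3 the transformations. Section 4 states the results, and Section 5 gives applications. Section 6 concludes and discusses limitations. Assumptions and proofs are in the appendices.

## 2. Setting

### 2.1 Signal

Let $B$ and $W$ be independent multivariate Brownian motions, independent of a $\sigma$-field $\mathcal H_0$. Put
$$\mathcal H_t=\mathcal H_0\vee\sigma(B_s:s\le t),\qquad \mathcal F_t=\mathcal H_t\vee\sigma(W_s:s\le t),$$
and write $\mathcal H=\mathcal H_1$ and $\mathcal F=\mathcal F_1$. The state process solves
$$S_t=S_0+\int_0^t b(V_s,S_s)\,ds+\int_0^t\beta(V_s,S_s)\,dB_s+\int_0^t\sigma(V_s,S_s)\,dW_s+J_t,\qquad t\in[0,1].$$
The efficient price $X$ consists of the first $d$ coordinates of $S$. The other coordinates are latent, as is the $(\mathcal H_t)$-adapted factor $V$. The volatility matrix $c_t=c(V_t,S_t)$ is the upper left $d\times d$ block of $\beta\beta^{\mathrm T}+\sigma\sigma^{\mathrm T}$.

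Assumption A-$\nu$ in Appendix A requires Lipschitz coefficients and a nondegenerate $\sigma$. It allows:

- elliptic diffusions, with feedback between price and volatility;
- volatility factors with leverage, long memory, or jumps of infinite variation;
- price jumps of activity index $\nu$, where $\nu=0$ covers finite activity.

### 2.2 Noise

Given $\mathcal F$, the $\varepsilon_i$ are independent and centered, with bounded fourth moments and covariance $\gamma(V_{i/n},S_{i/n})$. Their laws and the function $\gamma$ are unknown (Assumption A-$\gamma$).

### 2.3 Sampling

We write
$$Y^n=(Y_i)_{0\le i\le n},\qquad t_j=j/N,\qquad X^N=(X_{t_j})_{0<j<N},\qquad \theta=N/\sqrt n.$$

### 2.4 Notations

All bounds in the assumptions are expressed through one constant $K$. Constants $C$ depend only on $K$ and the dimensions.

For a partition $\mathcal T$ of $[0,1]$, let
$$\mathcal I_{\mathcal T}=\mathcal H_0\vee\sigma(B_s,S_s:s\in\mathcal T).$$
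This is a record of the latent path, and the statistician does not see it. Define
$$\mathrm{TV}_{\mathcal T}(U,U')=\mathbb E\,\mathrm{TV}\big(\mathcal L(U\mid\mathcal I_{\mathcal T}),\,\mathcal L(U'\mid\mathcal I_{\mathcal T})\big).$$
This is the total variation distance between the joint laws with the record. It dominates the distance between the marginal laws.

For experiments $\mathcal E=(P_m)$ and $\mathcal E'=(P'_m)$, the deficiency is $\delta(\mathcal E,\mathcal E')=\inf_Q\sup_m\mathrm{TV}(QP_m,P'_m)$, where $Q$ ranges over Markov kernels.

## 3. Methodology

Noise is removed in three steps:

1. average the data near each $t_j$;
2. convert nearby data into rolls of a die whose law encodes $(c,\gamma)$;
3. use the rolls to simulate the variance that the average lacks.

### 3.1 Local averages and dice

Set
$$\alpha=\frac1{96K^2},\qquad \lambda=\frac1{48K},\qquad \ell=(\alpha n)^{-1/2}.$$
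Define weights that vanish outside $[\frac14,\frac34]$ and on that interval equal
$$\varphi_0(s)=2,\qquad \varphi_r(s)=2\cos\big(4\pi r(s-\tfrac14)\big),\quad r=1,2.$$
The weights $\varphi_1,\varphi_2$ have unit $L^2$ norm and annihilate affine functions. For a standard Brownian bridge $\mathfrak b$,
$$\operatorname{Var}\int\varphi_0\mathfrak b=\frac16,\qquad \operatorname{Var}\int\varphi_r\mathfrak b=\kappa_r:=\frac1{16\pi^2r^2}.$$
For a cell $[u,u+\ell]$ and a path $x$, put
$$\langle x\rangle_r=\ell^{-1/2}\int_0^1\varphi_r(s)\,x_{u+\ell s}\,ds.$$
We read $Y$ as the step function $t\mapsto Y_{\lfloor nt\rfloor}$.

A cell produces one *roll* as follows. Choose $(r,v)$ uniformly from $\{1,2\}\times\{e_a+e_b:1\le a\le b\le d\}$. Then choose a sign with probabilities $\frac12\pm\frac14\cos(v^{\mathrm T}\langle Y\rangle_r)$. The roll is the triple $(r,v,\pm)$.

If $\langle Y\rangle_r\sim\mathcal N(0,\kappa_rc+\alpha\gamma)$, the sign probabilities are
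$$\tfrac12\pm\tfrac14\exp\{-\tfrac12v^{\mathrm T}(\kappa_rc+\alpha\gamma)v\}.$$
Call the resulting law $p(c,\gamma)$. Logarithms and linear algebra recover $(c,\gamma)$ smoothly from $p(c,\gamma)$.

The parameters range over the compact set $K^{-1}I\le c\le2K^2I$, $0\le\gamma\le KI$. On this set,
$$A(p(c,\gamma)):=\lambda^{-1}(c/12-2\alpha\gamma)-2I\ \ge\ I. \tag{3.1}$$
Using a cutoff, we extend $A$ to a smooth positive semidefinite function on the simplex.

### 3.2 Exact simulation

**Lemma 1.** *Let $\Pi$ be a compact subset of the interior of the simplex of laws on $q$ faces. Let $A$ be a smooth map from the simplex to the positive semidefinite $d\times d$ matrices. Let $a_1,\dots,a_m\ge0$ satisfy $\sum a_i\le a$, where $0<a\le1$.*

*There exist an auxiliary random element $\mathcal W$, an integer $L=L(\mathcal W)\ge0$, and a function of $(\mathcal W,D_1,\dots,D_L)$ whose law is exactly*
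$$\bigotimes_{i=1}^m\mathcal N\big(0,I+a_iA(p)\big)$$
*whenever the $D_l$ are i.i.d. with law $p\in\Pi$ and independent of $\mathcal W$. Moreover $\mathbb EL^6\le Ca$, where $C$ depends only on $(\Pi,A)$.*

We call $L$ the *load*. It does not depend on the rolls.

### 3.3 The two transformations

**Definition 1 (removing noise).** Center a *main cell* of length $\ell$ at each $t_j$. Follow it by $k=\lfloor1/(2N\ell)\rfloor$ *spare cells* of length $\ell$. Cut the rest of $[0,1]$ into cells with lengths in $[\ell,2\ell]$.

For $j=1,\dots,N-1$ in turn, run an independent copy of Lemma 1 with (3.1) and $m=a_1=a=1$. Feed it the rolls of the first $L_j$ unused spare cells to the right of $t_j$, and call its output $\xi_j$. With $\langle Y\rangle_0$ computed on the $j$th main cell and independent $g_j\sim\mathcal N(0,\lambda I)$, set
$$U_j=\sqrt\ell\,\big(\langle Y\rangle_0+g_j\big),\qquad Z_j=U_j+\sqrt{\ell\lambda}\;\xi_j .$$

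The construction rests on the identity
$$\big(c/6+2\alpha\gamma+\lambda I\big)+\lambda\big(I+A(p(c,\gamma))\big)=c/4. \tag{3.2}$$
Its right side is the variance of a bridge midpoint.

**Definition 2 (inserting noise).** Here take $\ell=2/N$. Use the cells $[t_2,t_4],[t_4,t_6],\dots$, leaving two boundary cells with lengths in $[\ell,2\ell]$.

An interior cell $[u,u+\ell]$ produces a roll $(v,\pm)$ as above, with $\langle Y\rangle_r$ replaced by
$$(2X_{u+\ell/2}-X_u-X_{u+\ell})/\sqrt\ell .$$
Let $p(c)$ be the law of the roll when this vector is $\mathcal N(0,c)$. Extend $A(p(c))=c$ as before.

For each interior cell, let $\mathcal K$ be the covariance matrix of a scalar Brownian bridge on the cell at the times $i/n\in[u,u+\ell)$. If $N\le n$, then $\operatorname{tr}(2\mathcal K)\le a:=n\ell^2$. Apply Lemma 1 to the eigenvalues of $2\mathcal K$, rotate back, and divide by $\sqrt2$. This simulates
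$$\mathcal N\big(0,\tfrac12I+\mathcal K\otimes c\big).$$
Treat the cells from left to right, taking the first unused rolls from the current cell onward.

The output $Y'_i$ is the linear interpolation of $X_u$ and $X_{u+\ell}$, plus independent $\mathcal N(0,\frac12I)$ noise, plus the simulated vector. On a boundary cell, $Y'_i$ is the value of $X$ at the inner endpoint plus independent $\mathcal N(0,I)$ noise.

In both definitions we output zero if the rolls run out. We also output zero if $N\ell$ in Definition 1, or $n\ell^2$ in Definition 2, exceeds a sufficiently small constant. The bounds below are trivial in that case.

## 4. Asymptotics and Inference

### 4.1 Comparison of the experiments

**Theorem 1 (removing noise).** *Assume A-$\nu$ and A-$\gamma$. Let $2\le N\le\sqrt n$ and $n^{-1/2}\le h\le1/N$. There is a partition $\mathcal T$ of mesh at most $Ch$, not depending on the model, such that*
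$$\mathrm{TV}_{\mathcal T}(Z,X^N)\le C\Big[(Nh)^{1/2}+(h\sqrt n)^{-1/4}+(\theta n^{\nu/4})^{1/2}\Big].$$
*For $\nu=0$ and $h=\theta^{1/3}/N$, the bound is at most $C\theta^{1/6}$.*

The transformation uses only $n$, $N$, $d$ and $K$. When $\theta\to0$, the record $\mathcal I_{\mathcal T}$ is of finer order than the sampling grid.

**Theorem 2 (inserting noise).** *Assume A-$0$ with $J=0$. Let the noise be i.i.d. $\mathcal N(0,I)$ and independent of $\mathcal F$. Let $\sqrt n\le N\le n$ and $1/N\le h\le1$. There is a partition $\mathcal T$ of mesh at most $Ch$, not depending on the model, such that*
$$\mathrm{TV}_{\mathcal T}(Y',Y^n)\le C\Big[(nh/N)^{1/2}+(Nh)^{-1/4}\Big].$$
*For $h=\theta^{4/3}/N$, the bound is at most $C\theta^{-1/3}$.*

**Theorem 3 (square-root law).** *Index $\mathcal N_n$ and $\mathcal C_N$ by all models of Theorem 2, with fixed dimensions and a fixed, sufficiently large $K$. Then both equivalences in (1.2) hold for every sequence $2\le N\le n$.*

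Restrictions on roughness, jump activity and feedback cannot be avoided.

**Proposition 1.** *Let $d=1$, $N\le n$, and let the noise be standard Gaussian.*

*(a) Let $H\in(0,\frac12]$. Index the experiments by the deterministic functions $c:[0,1]\to[\frac12,\frac32]$ with $H$-Hölder constant at most 1. For large $n$ and $N\ge n^{1/3}$,*
$$\delta(\mathcal N_n,\mathcal C_N)\ge C^{-1}\min\big(1,\,N^{7+4H}/n^{3+3H}\big)^{1/2}.$$

*(b) Index them by A-$\nu$, with $\nu\in(0,2)$ and $K$ large. If $N\ge n^{2/(4+\nu)+\epsilon}$ for some $\epsilon>0$, then $\liminf\delta(\mathcal N_n,\mathcal C_N)\ge\frac12$.*

*(c) Index them by all continuous martingales with adapted $c_t\in[1,3]$. If $N\to\infty$ along even integers, then $\liminf\delta(\mathcal N_n,\mathcal C_N)\ge\frac12$.*

Thus $H<\frac12$ or $\nu>0$ forces $N$ below $\sqrt n$ by a power of $n$.

### 4.2 Central limit theorems

Let $r$ be positive, nonincreasing and regularly varying with negative index. A *target* $\Psi$ is an $\mathcal F$-measurable element of a separable Banach space. Call it *$r$-regular* if there are $\mathcal I_{\mathcal T}$-measurable $\Psi_{\mathcal T}$ such that
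$$\|\Psi-\Psi_{\mathcal T}\|\big/r\big(1/\operatorname{mesh}\mathcal T\big)$$
is tight, uniformly over $\mathcal T$ and over the models considered.

Model parameters and functionals of $J$ are regular for every $r$. For Lipschitz $f$, the targets $f(V_t,S_t)$ and $\int f(V_t,S_t)\,dt$ are regular for $r(x)=x^{-1/2}$, by parts (i)–(iii) of A-$\nu$. They are then regular for all slower rates.

**Corollary 1.** *Assume A-$0$ and A-$\gamma$, and let $N\to\infty$ with $N=o(\sqrt n)$. Let $\Psi$ be $r$-regular, and let $F_N$ and $G_N$ be any statistics. Suppose that*
$$\Big(\frac{F_N(X^N)-\Psi}{r(N)},\ G_N(X^N)\Big)$$
*converges in law, stably with respect to $\mathcal H\vee\sigma(S)$. Then the same holds, with the same limit, when $X^N$ is replaced by $Z$.*

Variance estimators, bias corrections and critical values can therefore be used unchanged.

**Remark 1.** The proof of Theorem 1 also applies to any shifted grid of spacing $1/N$ in $[1/N,1-1/N]$. So Corollary 1 covers procedures on any compact subinterval of $(0,1)$, with both endpoints observed.

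**Remark 2.** The constant $K$ need not be known, since Corollary 1 persists when $K=K_n\to\infty$ slowly enough. The same choice permits localization. It suffices that $(S,Y,\Psi)$ agrees, outside an event of arbitrarily small probability, with a model satisfying the assumptions.

### 4.3 Rates of convergence

Call a rate $r_n$ *attainable* over a family of models if some estimators, possibly randomized, make $\|\widehat\Psi_n-\Psi\|/r_n$ asymptotically tight, uniformly over the family. For rates, there is no loss from taking $N=o(\sqrt n)$.

**Corollary 2.** *Consider any family of models satisfying A-$0$ and A-$\gamma$ with common $K$ and dimensions. Let $\Psi$ be $r$-regular. If $r(N)$ is attainable from $X^N$, then $r(\sqrt n)$ is attainable from $Y^n$. Under the assumptions of Theorem 2, the converse also holds.*

## 5. Applications

**Example 1 (nonlinear functionals).** Let $g$ be smooth and let $[s_0,s_1]\subset(0,1)$. Under their respective regularity conditions, the noise-free estimators $F_N$ of Jacod and Rosenbaum [12] and Li and Liu [17] satisfy
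$$\sqrt N\Big(F_N(X^N)-\int_{s_0}^{s_1}g(c_t)\,dt\Big)\longrightarrow\mathcal{MN}(0,\Sigma_g)$$
stably in law, where
$$\Sigma_g=\int_{s_0}^{s_1}\sum_{j,k,l,m}\partial_{jk}g(c_t)\,\partial_{lm}g(c_t)\,\big(c_t^{jl}c_t^{km}+c_t^{jm}c_t^{kl}\big)\,dt .$$
If A-$0$ and A-$\gamma$ also hold, Corollary 1 gives the same limit for $F_N(Z)$ whenever $N=o(\sqrt n)$. The studentized versions transfer too.

The result of [17] allows long memory. Within our model, this answers the question raised in [5], at rates arbitrarily close to $n^{-1/4}$.

**Example 2 (principal components).** Eigenvalues are Lipschitz functions of $c$, so integrated eigenvalues are regular targets. Under its spectral separation conditions, the eigenvalue inference of [2] applies to $Z$. Its spot estimates are positive semidefinite, and its rate can be arbitrarily close to $n^{-1/4}$. The positive semidefinite procedure of [5] is slower than $n^{-1/5}$.

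**Example 3 (other problems).** The same $Z$ serves for jump tests [1] and for parametric inference on diffusion coefficients [9]. It also serves for volatility of volatility [23] and the leverage effect [24], when these are integrals of Lipschitz functions of $(V,S)$. In each case one checks only the hypotheses of the noise-free theorem and ours.

## 6. Conclusion

For the models considered here, $n$ noisy prices can be exchanged for about $\sqrt n$ exact ones, and no other order is possible. A noise-free limit theorem therefore yields a noise-robust one without further analysis.

The result concerns validity and rates. It does not give efficient variances, and its constants have not been tuned for practice. It assumes nondegenerate volatility, regular sampling and conditionally independent noise. It also does not contain the theorem of [5], which treats one class of targets under general Itô dynamics with $\nu<1$. Proposition 1 shows that noise cannot be removed uniformly at the square-root scale in that generality.

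## Appendix A. Assumptions

**Assumption A-$\nu$** (signal, $0\le\nu<2$).

(i) The functions $b,\beta,\sigma$ are bounded by $K$ and $K$-Lipschitz, and $\sigma\sigma^{\mathrm T}\ge K^{-1}I$.

(ii) $S_0$ and the càdlàg process $J$ are $\mathcal H_0$-measurable, with $J_0=0$. The process $V$ is càdlàg, square-integrable and $(\mathcal H_t)$-adapted. Moreover
$$\mathbb E|V_t-V_s|^2+\mathbb E|J_t-J_s|^2\le K|t-s|.$$

(iii) For every partition $\mathcal P$ and $u\in\mathcal P$, the variable $V_u^{\mathcal P}=\mathbb E[V_u\mid\mathcal H_0,\ B_v:v\in\mathcal P,\ v\le u]$ satisfies
$$\mathbb E|V_u-V_u^{\mathcal P}|^2\le K\operatorname{mesh}\mathcal P.$$

(iv) For $s<t$,
$$\mathbb E\Big[1\wedge\sup_{u\in[s,t]}\frac{|J_u-J_s|^2}{t-s}\Big]\le K(t-s)^{1-\nu/2}.$$

**Assumption A-$\gamma$** (noise). Given $\mathcal F$, the $\varepsilon_i$ are independent and centered, with covariance $\gamma(V_{i/n},S_{i/n})$ and $\mathbb E[|\varepsilon_i|^4\mid\mathcal F]\le K$. The function $\gamma$ is bounded by $K$ and $K$-Lipschitz.

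All randomness independent of $(B,W)$ can be placed in $\mathcal H_0$. In particular $V$ and $J$ may jump together. Condition (iii) holds in the following cases.

- $V$ is $\mathcal H_0$-measurable.
- $V$ solves a Lipschitz equation driven by $B$ and an $\mathcal H_0$-measurable square-integrable Lévy process. Its Euler scheme has mean-square error $O(\operatorname{mesh}\mathcal P)$.
- $V_t=\int_0^tk(t-s)\,dB_s$, where $k$ vanishes on the negative axis and $\int_{-\infty}^1|k(x)-k(x-y)|^2dx\le Cy$. This includes $k(x)=x_+^{H-1/2}$ for $\frac12\le H<1$.

In the last case the error in (iii) is
$$\sum_{\text{cells }E\subset[0,u]}\frac1{|E|}\iint_{s<s'\in E}|k(u-s)-k(u-s')|^2\,ds\,ds'\le\int_0^{\operatorname{mesh}\mathcal P}y^{-1}Cy\,dy .$$

## Appendix B. Theoretical preliminaries for proofs

### B.1 Hellinger bounds

Write $\mathsf H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$, so that $\mathrm{TV}\le\mathsf H$. The function $\mathsf H^2$ is jointly convex, subadditive over products and weakly lower semicontinuous. For kernels $R$ and $R'$,
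$$\mathsf H^2(P\otimes R,\,Q\otimes R')\le\mathsf H^2(P,Q)+\sup_z\mathsf H^2(R_z,R'_z). \tag{B.1}$$
For covariance matrices bounded below,
$$\mathsf H^2\big(\mathcal N(m,\Sigma),\mathcal N(m',\Sigma')\big)\le C\big(|m-m'|^2+\|\Sigma-\Sigma'\|^2\big). \tag{B.2}$$
For dice with face probabilities bounded below, $\mathsf H^2(p,p')\le C|p-p'|^2$.

The next inequality is classical; compare [13, Section V.4].

**Lemma 2.** *Let $P,Q$ be laws of a finite sequence, with successive conditional laws $P_i,Q_i$. Then*
$$\mathrm{TV}(P,Q)\le3\Big(\mathbb E_Q\sum_i\mathsf H^2(P_i,Q_i)\Big)^{1/2}.$$

*Proof.* Let $R_i$ be the likelihood ratio $dP/dQ$ after $i$ steps, and let $\tau$ be the first $i$ with $R_i>4$. The laws stopped at $\tau$ have squared Hellinger distance
$$\eta^2=\sum_i\mathbb E_Q\big[1_{\{\tau\ge i\}}\sqrt{R_{i-1}}\,\mathsf H^2(P_i,Q_i)\big]\le2\,\mathbb E_Q\sum_i\mathsf H^2(P_i,Q_i).$$
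Also $Q(\tau<\infty)\le\eta^2$. Hence $\mathrm{TV}(P,Q)\le\min(1,\eta+\eta^2)\le2\eta$. ∎

**Lemma 3.** *Let $\eta_1,\dots,\eta_m$ be independent centered vectors with $\mathbb E|\eta_i|^4\le C/m^2$ and total covariance $\Gamma$. Let $g\sim\mathcal N(0,\lambda I)$ be independent of them. Then*
$$\mathsf H^2\Big(\mathcal L\big(\textstyle\sum\eta_i+g\big),\ \mathcal N(0,\Gamma+\lambda I)\Big)\le C/m.$$

*Proof.* For $|f|\le1$, the function $F(x)=\mathbb Ef(x+g)$ has derivatives up to order six bounded by $C$. Replace the $\eta_i$ successively by Gaussian vectors with the same covariances. Taylor's formula gives, with $G\sim\mathcal N(0,\Gamma)$,
$$\mathbb EF\big(\textstyle\sum\eta_i\big)-\mathbb EF(G)=\frac16\sum_i\mathbb E[\eta_i^{\otimes3}]\cdot\mathbb E\nabla^3F(\Sigma_i)+O(1/m).$$
Here $\Sigma_i$ is the hybrid sum with its $i$th term omitted. The same replacement gives $\mathbb E\nabla^3F(\Sigma_i)=\mathbb E\nabla^3F(G)+O(m^{-1/2})$.

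So the two densities $f_1,f_0$ in the statement satisfy $\|f_1-f_0(1+\rho)\|_1\le C/m$. Here $\rho$ is a cubic Hermite polynomial with $\int\rho^2f_0\le C/m$. Finally,
$$(\sqrt{f_1}-\sqrt{f_0})^2\le2|f_1-f_0(1+\rho)|+2\rho^2f_0.\qquad∎$$

### B.2 Proof of Lemma 1

*Step 1: bounded unbiased estimators.* Use the coordinates $p_1,\dots,p_{q-1}$ and put $s=q+12$. Let $f$ be smooth on the simplex. After multiplication by a fixed cutoff equal to one on $\Pi$,
$$f(p)=\sum_{\zeta\in\mathbb Z^{q-1}}f_\zeta e^{\mathrm i\zeta\cdot p}\quad\text{on }\Pi,\qquad |f_\zeta|\le C\|f\|_{C^s}(1+|\zeta|)^{-s}.$$
Draw $\zeta$ with probability $P_\zeta$ proportional to $(1+|\zeta|)^{-s}$. Put
$$\zeta_q=0,\qquad \mu=1+|\zeta|^2,\qquad \kappa=(1+|\zeta|^2/\mu^2)^{1/2}.$$
Draw $L'\sim\text{Poisson}(\mu\kappa)$ and set
$$\widehat f=\operatorname{Re}\Big\{\frac{f_\zeta}{P_\zeta}\,e^{\mu(\kappa-1)}\prod_{l=1}^{L'}\frac{1+\mathrm i\zeta_{D_l}/\mu}{\kappa}\Big\}.$$
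The Poisson generating function gives $\mathbb E\widehat f=f(p)$. Each factor in the product has modulus at most one, and $\mu(\kappa-1)\le\frac12$. Hence $|\widehat f|\le C\|f\|_{C^s}$. The choice of $s$ gives $\mathbb EL'^6\le C$.

*Step 2: coins.* Consider a family of smooth functions $\psi$, bounded in $C^{s+1}$, with values in $[\epsilon,1-\epsilon]$. Let $\widehat p_l$ be the empirical law of $l$ rolls. The Bernstein polynomials $\mathbb E_p\psi(\widehat p_l)$ converge to $\psi$ in $C^s$, uniformly over the family.

Fix $l$ so large that Step 1, applied to $f=\psi-\mathbb E_p\psi(\widehat p_l)$, gives $|\widehat f|\le\epsilon$. Then $\psi(\widehat p_l)+\widehat f$ lies in $[0,1]$ and has mean $\psi(p)$. Comparing it with a uniform variable gives a coin with success probability exactly $\psi(p)$. Its load is $l+L'$.

*Step 3: rejection.* Let $\bar A=1+\sup\|A\|$, and propose independent $z_i\sim\mathcal N(0,(1+a_i\bar A)I)$. With $C_0=1+d\bar A/2$, the ratio of the target density to the proposal density is $\exp\{aC_0-aF_z(p)\}$, where
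$$aF_z=aC_0-\frac12\sum_i\log\det\big[(1+a_i\bar A)(I+a_iA)^{-1}\big]+\frac12\sum_iz_i^{\mathrm T}\Big[(I+a_iA)^{-1}-\frac I{1+a_i\bar A}\Big]z_i .$$
Each log-determinant lies in $[0,da_i\bar A]$. Each matrix in the last sum lies between $a_iI/C$ and $Ca_iI$. The $p$-derivatives of both are $O(a_i)$.

Put $R=1+\sum a_i|z_i|^2/a$, which has uniformly bounded moments of each order. Then
$$R/C_1\le F_z\le C_1R,\qquad \|F_z\|_{C^{s+1}}\le CR.$$
So Step 2 applies to the family $\psi_z=1-F_z/(2C_1R)$.

Draw $P\sim\text{Poisson}(2C_1aR)$, flip $P$ independent $\psi_z$-coins, and accept $z$ if all succeed. The acceptance probability is $e^{-aF_z(p)}$. In independent repetitions, the first accepted proposal therefore has the target law.

A trial with $P=0$ is accepted whatever the rolls are, and this event has probability at least $1/C$. Let $L$ be the total load of the trials before the first such trial. It depends only on the auxiliary variables. The load of one trial has sixth moment at most $C\,\mathbb EP^6\le Ca$. Minkowski's inequality gives
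$$\|L\|_6\le(Ca)^{1/6}\sum_{l\ge0}(1-1/C)^{l/6}.\qquad∎$$

### B.3 The queue

**Lemma 4.** *Let $k\ge1$ and $a\le1$. Let the $L_j$ be independent nonnegative integers with $\mathbb EL_j^6\le Ca$ and $\mathbb EL_j\le k/2$. Put $w_1=0$ and $w_{j+1}=(w_j+L_j-k)^+$. Then*
$$\mathbb Ew_j\le Ca/k,\qquad \mathbb E[L_j(w_j+L_j)]\le Ca.$$

*Proof.* Let $\Sigma_m$ be the centered sum of the $m$ loads preceding $j$. Then
$$w_j\le\sum_m(\Sigma_m-mk/2)^+\le\sum_m\Sigma_m^6/(mk/2)^5.$$
The Marcinkiewicz–Zygmund inequality gives $\mathbb E\Sigma_m^6\le Cm^3a$, which proves the first bound. The second follows because $w_j$ and $L_j$ are independent. ∎

### B.4 Comparison with the Euler scheme

Let $\mathcal P$ be a partition whose cell lengths lie in $[\ell,2\ell]$, and write $\chi=(b,\beta,\sigma)$. The Euler scheme $\widetilde S$ uses the same $S_0,B,W,J$ as $S$. On the cell starting at $u$, its coefficients are $\widetilde\chi_t=\chi(V_u^{\mathcal P},\widetilde S_u)$.

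**Lemma 5.** *Let $0=s_0<\dots<s_M=1$ have mesh at most $h$. Let $O_i$ be an $\mathcal H$-measurable Markov kernel from paths on $[s_{i-1},s_i]$ to a Polish space. Suppose that*
$$\mathsf H^2\big(O_i(x),O_i(x')\big)\le\int|x_t-x'_t|^2\,\mu_i(dt)$$
*for deterministic finite measures $\mu_i$ on $[s_{i-1},s_i]$, with masses $|\mu_i|$ summing to $|\mu|$. Let $O$ apply these kernels independently. Then, jointly with $\mathcal H$, the laws of*
$$\big((S_{s_i})_i,\ O(S)\big)\qquad\text{and}\qquad\big((\widetilde S_{s_i})_i,\ O(\widetilde S)\big)$$
*differ in total variation by at most $C\big(|\mu|h\ell+\sqrt{M\ell}\big)^{1/2}$.*

*Proof.* We may assume $M\ell\le1$.

*Step 1: reduction to one block.* Fix $[s,e]=[s_{i-1},s_i]$ and put $\Delta=e-s$. For processes $\xi,\xi'$ on this block, define the pseudometric
$$D(\xi,\xi')^2=\mathbb E\,\mathsf H^2\Big(\mathcal L\big(O_i(\xi),\xi_e\mid\mathcal H\vee\mathcal F_s\big),\ \mathcal L\big(O_i(\xi'),\xi'_e\mid\mathcal H\vee\mathcal F_s\big)\Big).$$
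Let $S^\circ$ solve the true equation on $[s,e]$, started from $\widetilde S_s$.

The strong solution is a measurable function of its starting point, of $\mathcal H$, and of the increments of $W$ on the block. Those increments are independent of $\mathcal H\vee\mathcal F_s$. So, given $\mathcal H$, the next step of the true sequence depends on its past only through the current state.

Apply Lemma 2 given $\mathcal H$, with the Euler law as $Q$, and use convexity. It then suffices to prove
$$D(S^\circ,\widetilde S)^2\le C\big(\sqrt{\Delta\ell}+\ell+|\mu_i|\Delta\ell\big), \tag{B.3}$$
because $\sum_i\sqrt{\Delta_i\ell}\le\sqrt{M\ell}$.

Write $\chi_t^\circ=\chi(V_t,S_t^\circ)$. Assumption A-$\nu$ gives $\mathbb E|\widetilde\chi_t-\chi(V_t,\widetilde S_t)|^2\le C\ell$. Itô's isometry and Gronwall's lemma then give, on $[s,e]$,
$$\mathbb E|S_t^\circ-\widetilde S_t|^2\le C\Delta\ell,\qquad \mathbb E|\chi_t^\circ-\widetilde\chi_t|^2\le C\ell, \tag{B.4}$$
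$$\mathbb E|\chi_t^\circ-\chi_{t'}^\circ|^2\le C|t-t'|,\qquad \mathbb E|\widetilde\chi_t-\widetilde\chi_{t'}|^2\le C(|t-t'|+\ell). \tag{B.5}$$

*Step 2: frozen coefficients.* Let $\tau\in[s,e)$ and $\delta=e-\tau$. Suppose that on $[\tau,e]$ the adapted processes $\xi,\xi'$ are driven by $B,W,J$ with constant $\mathcal F_\tau$-measurable coefficients $\chi,\chi'$ obeying the bounds in (i). We claim that
$$D(\xi,\xi')^2\le C\big(\delta^{-1}+|\mu_i|\big)\,\mathcal D,\qquad \mathcal D:=\sup_{t\le\tau}\mathbb E|\xi_t-\xi'_t|^2+\delta\,\mathbb E|\chi-\chi'|^2. \tag{B.6}$$

By convexity we may condition further on $\mathcal F_\tau$ and on the bridge $\mathfrak b$ of $W$ over $[\tau,e]$, extended by zero. Put $l_t=(t-\tau)^+/\delta$. Then
$$\xi_t=m_t+\sigma\mathfrak b_t+l_t\,\sigma(W_e-W_\tau),$$
where $m$ is $\mathcal H\vee\mathcal F_\tau$-measurable. The same holds for $\xi'$, and $\mathbb E|m_t-m'_t|^2\le C\mathcal D$.

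The endpoint $\xi_e$ is conditionally $\mathcal N(m_e,\delta\sigma\sigma^{\mathrm T})$. By (B.2), the endpoints contribute at most $C\mathcal D/\delta$. Given a common endpoint, the two paths differ by
$$(m_t-m'_t)-l_t(m_e-m'_e)+(\sigma-\sigma')\mathfrak b_t .$$
This does not depend on the endpoint, and its second moment is at most $C\mathcal D$. Now (B.1) gives (B.6).

*Step 3: successive freezing.* Let $\xi^\tau$ denote $\xi$ with its coefficients frozen from time $\tau$ onward. Choose
$$\delta=\min(\Delta,\sqrt{\Delta\ell}),\qquad \delta_m=2^{-m}\delta,\qquad \tau_m=e-\delta_m.$$
By (B.4) and (B.6),
$$D\big((S^\circ)^{\tau_0},\widetilde S^{\tau_0}\big)^2\le C\big(\delta^{-1}+|\mu_i|\big)\Delta\ell.$$

Next apply (B.6) at time $\tau_{m+1}$, together with (B.5). This gives
$$D(\xi^{\tau_m},\xi^{\tau_{m+1}})^2\le C(1+|\mu_i|\delta)\times\begin{cases}\delta_m,&\xi=S^\circ,\\ \delta_m+\ell,&\xi=\widetilde S.\end{cases}$$
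For $\widetilde S$, the distance is zero unless $(\tau_m,\tau_{m+1}]$ meets $\mathcal P$. Among the $m$ with $\delta_m<\ell$, this happens at most once.

In both cases $\xi^{\tau_m}\to\xi$ uniformly, almost surely. Summing the distances and using lower semicontinuity,
$$D(\xi,\xi^{\tau_0})^2\le C(1+|\mu_i|\delta)(\delta+\ell).$$
The triangle inequality now gives (B.3). ∎

## Appendix C. Derivation for Theorem 1

Let $\mathcal P$ be the partition of Definition 1. Choose $\mathcal T\subset\mathcal P$ with mesh at most $Ch$ and at most $C/h$ points. We may assume that $N\ell$ is small enough for $k\ge2\,\mathbb EL_j$.

In Lemma 4, $w_j$ counts the spare cells to the right of $t_j$ taken by earlier outputs. The rolls run out only if $w_N>0$, which has probability at most $C/k\le CN\ell$.

Condition on all the auxiliary elements $\mathcal W_j$, outside this event. The set of used cells, main and spare, is then deterministic. Its size $\Lambda$ satisfies $\mathbb E\Lambda\le CN$. The output $Z$ is a fixed function of the vector $\mathcal R$ formed by the $U_j$ and the used rolls. The bounds below are averaged over the $\mathcal W_j$ by Jensen's inequality.

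### C.1 Gaussian noise

We define an ideal kernel $O$. On a used cell starting at $u$, put $\gamma_u=\gamma(V_u^{\mathcal P},x_u)$, and compute $\langle x\rangle_r$ from the first $d$ coordinates of $x$.

- A main cell outputs $\sqrt\ell\,\big(\langle x\rangle_0+\mathcal N(0,2\alpha\gamma_u+\lambda I)\big)$.
- A spare cell outputs a roll with sign probabilities $\frac12\pm\frac14\cos(v^{\mathrm T}\langle x\rangle_r)\,e^{-\alpha v^{\mathrm T}\gamma_uv/2}$.

Given $\mathcal F$, the components of $\mathcal R$ are independent, because they use disjoint noise variables. Write
$$\langle Y\rangle_r=\langle X\rangle_r+e_r+\eta_r.$$
The discretization error $e_r$ is $\mathcal F$-measurable, with $\mathbb E|e_r|^2\le C/(n\ell)\le C\ell$. The noise term $\eta_r$ is a sum of order $1/\ell$ conditionally independent centered terms, each with conditional fourth moment $O(\ell^2)$. Since $1/(n\ell^2)=\alpha$, its conditional covariance $\Gamma_r$ satisfies
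$$\mathbb E\big\|\Gamma_r-\alpha\|\varphi_r\|_2^2\,\gamma(V_u^{\mathcal P},S_u)\big\|^2\le C\ell.$$

For a main cell, Lemma 3 and (B.2) bound the expected squared Hellinger distance from the ideal output by $C\ell$. Testing Lemma 3 against a cosine gives
$$\mathbb E\big[\cos v^{\mathrm T}(y+\eta_r)\mid\mathcal F\big]=\cos(v^{\mathrm T}y)\,e^{-v^{\mathrm T}\Gamma_rv/2}+O(\sqrt\ell).$$
So the same bound holds for a roll. Replacing $\mathcal R$ by $O(S)$ therefore costs at most $C(N\ell)^{1/2}$ in total variation, jointly with $\mathcal F$.

### C.2 Passage to the Euler scheme

On each used cell,
$$\mathsf H^2\big(O(x),O(x')\big)\le C\Big(\ell^{-2}\int_u^{u+\ell}|x_t-x'_t|^2\,dt+|x_u-x'_u|^2\Big).$$
So Lemma 5 applies on $\mathcal T$ with $|\mu|\le C\Lambda/\ell$. Replacing $S$ by $\widetilde S$, both in $O$ and in the record, costs at most
$$C\big(Nh+\sqrt{\ell/h}\big)^{1/2}.$$

### C.3 Exact simulation of the midpoints

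Condition on $\mathcal G=\mathcal H_0\vee\sigma(B_u,W_u:u\in\mathcal P)$. This determines the Euler record. It also determines the values $\widetilde c_u,\widetilde\gamma_u$ of $c,\gamma$ at $(V_u^{\mathcal P},\widetilde S_u)$. On a used cell,
$$\widetilde X_{u+\ell s}=\big(\text{a }\mathcal G\text{-measurable affine function of }s\big)+\sqrt\ell\,\mathfrak b_s+\big(J^X_{u+\ell s}-J^X_u\big).$$
Here $J^X$ denotes the price coordinates of $J$, and $\mathfrak b$ is a Brownian bridge with covariance parameter $\widetilde c_u$. The bridges of different cells are conditionally independent.

Delete the last term on all used cells, both in $O(\widetilde S)$ and in $\widetilde X^N$. On each cell, this changes either law by a squared Hellinger distance of at most $C\big(1\wedge\sup|J_t-J_u|^2/\ell\big)$. By (iv), the total cost is at most $C(N\ell^{1-\nu/2})^{1/2}$.

Let $m_j$ be the midpoint value of the affine part on the $j$th main cell. Let $\widetilde c_j,\widetilde\gamma_j$ be the parameters of that cell. After the deletion, the variables $\widetilde X_{t_j}$ are conditionally independent, with
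$$\widetilde X_{t_j}\sim\mathcal N(m_j,\ \ell\,\widetilde c_j/4). \tag{C.1}$$
The $U_j$ and the rolls are also conditionally independent. The roll of the cell starting at $u$ has law $p(\widetilde c_u,\widetilde\gamma_u)$, and
$$U_j\sim\mathcal N\big(m_j,\ \ell(\widetilde c_j/6+2\alpha\widetilde\gamma_j+\lambda I)\big).$$

The $m$th spare cell to the right of $t_j$ lies within $Cm\ell$ of $t_j$. Its parameters therefore differ from $(\widetilde c_j,\widetilde\gamma_j)$ by at most $Cm\ell$ in expected squared norm. Replace every roll used by output $j$ with a roll of law $p(\widetilde c_j,\widetilde\gamma_j)$. By Lemma 4, the cost is at most
$$C\Big(\ell\sum_j\mathbb E[L_j(w_j+L_j)]\Big)^{1/2}\le C(N\ell)^{1/2}.$$

On the event that the rolls run out, supply ideal rolls as well. This costs only the probability of that event.

Now integrate over the $\mathcal W_j$. By Lemma 1, the $\xi_j$ have exactly the laws $\mathcal N\big(0,I+A(p(\widetilde c_j,\widetilde\gamma_j))\big)$. Given $\mathcal G$, they are independent of each other and of the $U_j$. By (3.2), $Z$ has exactly the law (C.1).

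### C.4 Return to the true process

Apply Lemma 5 to $\mathcal T\cup\{t_j\}$, with no observation kernels. This partition has at most $C/h$ points. Replacing $\widetilde X^N$ and the Euler record by $X^N$ and the true record costs at most $C(\ell/h)^{1/4}$.

Adding all the costs, and using $\ell\asymp n^{-1/2}\le h$, proves Theorem 1. ∎

## Appendix D. Derivation for Theorem 2

Now $\ell=2/N$, and we may assume that $a=n\ell^2$ is small. Then $\mathbb EL_j\le\frac12$, so Lemma 4 applies with $k=1$. The rolls run out with probability at most $Ca$. The expected number of rolls used is at most $Ca/\ell$.

Let $\mathcal P$ be the partition of Definition 2. Choose $\mathcal T\subset\mathcal P$ and condition on the $\mathcal W_j$ as in Appendix C.

*Passage to the Euler scheme.* The used rolls, the interpolations with their added Gaussian noise, and the boundary outputs form a kernel of the type in Lemma 5. Each observation time contributes mass at most $C$, and each roll contributes at most $C/\ell$. Thus
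$$\mathbb E|\mu|\le C(n+a/\ell^2)\le Cn.$$
Replacing $S$ by $\widetilde S$ costs at most
$$C\big(nh\ell+\sqrt{\ell/h}\big)^{1/2}. \tag{D.1}$$

*Exact simulation.* Given $\mathcal G$, the rolls are independent with laws $p(\widetilde c_u)$. Replace the rolls used by cell $j$ with rolls of law $p(\widetilde c_j)$. As in C.3, the cost is at most
$$C\Big(\ell\sum_j\mathbb E[L_j(w_j+L_j)]\Big)^{1/2}\le C\sqrt a.$$
After integration over the $\mathcal W_j$, the output on an interior cell is the linear interpolation plus a $\mathcal N(0,I+\mathcal K\otimes\widetilde c_j)$ vector. These vectors are independent across cells. This is exactly the conditional law of $(\widetilde X_{i/n}+\varepsilon_i)$ on the interior cells.

The boundary cells contain $O(n\ell)$ observation times. At each, $\widetilde X_{i/n}$ differs from its value at the inner endpoint by $O(\ell)$ in expected squared norm. By (B.2) and convexity, correcting these outputs costs at most $C\sqrt a$.

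*Return to the true process.* Apply Lemma 5 to the kernel that adds standard Gaussian noise to the price at the times $i/n$. Here $|\mu|\le Cn$, so the cost is again (D.1). Since $a\le Cnh\ell$, Theorem 2 follows. ∎

## Appendix E. Derivation for Proposition 1 and Theorem 3

For any two models, the triangle inequality gives
$$\delta(\mathcal E,\mathcal E')\ge\tfrac12\big[\mathrm{TV}(P'_0,P'_1)-\mathrm{TV}(P_0,P_1)\big]. \tag{E.1}$$
We also use [7, Theorem 1.1]. For positive definite $\Sigma,\Sigma'$, with absolute constants and $\|\cdot\|_F$ the Frobenius norm,
$$\mathrm{TV}\big(\mathcal N(0,\Sigma),\mathcal N(0,\Sigma')\big)\asymp1\wedge\big\|\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}\big\|_F. \tag{E.2}$$
All examples have $X_0=0$ and no drift. For higher dimensions, append independent Brownian coordinates.

### E.1 Proposition 1(a)

Fix a small smooth function $f$ supported in $[-1,1]$, with $f(0)>0$. For a small constant $\kappa$, set
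$$\rho=\kappa\min(N^2n^{-3/2},N^{-1}),\qquad \omega=\min(\rho^H,\rho^{-1}N^{-3/2}),$$
$$G(t)=\omega\rho\sum_{j\text{ odd}}f\big((t-t_j)/\rho\big).$$
Compare $c=1$ with $c=1+G'$. Both are admissible, since $\omega\le\rho^H$. Put $x=\omega\rho N^{3/2}\le1$.

Each noise-free increment changes variance by $\pm\omega\rho f(0)$. By (E.2), the noise-free laws are at distance at least $x/C$.

For the noisy laws, let $\mathbf L$ be the $n\times n$ lower triangular matrix of ones, and let $\mathbf G=\operatorname{diag}(G(i/n))$. The covariance matrices of $(Y_1,\dots,Y_n)$ satisfy
$$\Sigma=I+\mathbf L\mathbf L^{\mathrm T}/n,\qquad \Sigma'-\Sigma=\mathbf L\mathbf G+\mathbf G\mathbf L^{\mathrm T}-\mathbf G.$$
Whenever $\mathbf Le_j=y+\mathbf Lz/\sqrt n$, we have $|\Sigma^{-1/2}\mathbf Le_j|^2\le|y|^2+|z|^2$. Approximate the step $\mathbf Le_j$ by a linear ramp $\mathbf Lz/\sqrt n$ of length $\lceil\sqrt n\rceil$. Both $|y|^2$ and $|z|^2$ are then $O(\sqrt n)$.

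Since $\Sigma\ge I$, (E.2) bounds the noisy distance by
$$C\Big(\sqrt n\sum_iG(i/n)^2\Big)^{1/2}\le Cx\Big(\frac{\sqrt n\,(n\rho+1)}{N^2}\Big)^{1/2}\le Cx\big(\kappa+n^{-1/6}\big)^{1/2}.$$
For small $\kappa$ and large $n$, (E.1) gives $\delta\ge x/C$. Finally $x=\min(1,\rho^{1+H}N^{3/2})$, which has the stated order. ∎

### E.2 Proposition 1(b) and (c)

For (b), put $x=N^{-1/2}\log N$ and $\tau=x^\nu/N$. Let $\Theta$ be uniform on the union of the intervals $(t_j-\tau,t_j)$ over odd $j\in[3,N-2]$. Add to $W$ a single jump of size $x$, at time $\Theta$ in one model and at time $\Theta+\tau$ in the other. The jump time has density $O(x^{-\nu})$, so A-$\nu$ holds.

With probability tending to one, the largest noise-free increment contains the jump. The parity of its index then identifies the model. Given $\Theta$, the two noisy samples differ by a shift of size $x$ in at most $n\tau+1$ coordinates. Their distance is at most $x\sqrt{n\tau+1}\to0$. Now apply (E.1).

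For (c), take $c=1$ up to time $\frac12$, and $c=2\pm\operatorname{sign}\sin(mX_{1/2})$ afterward. The two signs define the two models. The noise-free sample contains $X_{1/2}$ and consistently estimates the later variance. It therefore separates the models, uniformly in $m$.

For fixed $n$, let $m\to\infty$. By the Riemann–Lebesgue lemma and Scheffé's lemma, both noisy laws converge in total variation to the same equal mixture of the two variance regimes. Apply (E.1) again. ∎

### E.3 Theorem 3

Theorems 1 and 2 give sufficiency. Proposition 1(a) with $H=\frac12$ gives necessity in the first equivalence.

For the second, we use an aliasing example in the spirit of [22]. Suppose that $N\le\theta_0\sqrt n$ along a subsequence. Let $N'$ be the least multiple of $N$ with $N'\ge\sqrt n$. For a small constant $\kappa$, compare
$$c=1\qquad\text{and}\qquad c=1+\kappa N'^{-1/2}\sin(2\pi N't).$$
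Both are admissible, and they give the same law of $X^N$.

In each period, take as a cell the interval on which the sine is at least $\frac12$, and compute $\langle Y\rangle_1$ on it. These $N'$ statistics are independent centered Gaussian variables. Their variances are bounded in terms of $\theta_0$. Under the second model, each variance is larger by at least $N'^{-1/2}/C$.

By (E.2), the two noisy laws stay a positive distance apart. By (E.1), $\delta(\mathcal C_N,\mathcal N_n)$ does not tend to zero. ∎

## Appendix F. Derivation for Corollaries 1 and 2

*Corollary 1.* Apply Theorem 1 with $h=\theta^{1/3}/N$. The mesh of $\mathcal T$ is $o(1/N)$, so $\Psi-\Psi_{\mathcal T}=o_p(r(N))$.

Let $\Xi$ be bounded and $\mathcal H\vee\sigma(S)$-measurable. Since $B$ and $S$ are continuous in probability, $\mathbb E[\Xi\mid\mathcal I_{\mathcal T}]\to\Xi$ in $L^1$. Test stable convergence against $\Xi$ times a bounded Lipschitz function. With vanishing error, we may replace $\Xi$ and $\Psi$ by their $\mathcal I_{\mathcal T}$-measurable approximations. The resulting expectations for $Z$ and $X^N$ differ by $O(\mathrm{TV}_{\mathcal T}(Z,X^N))$, which tends to zero. ∎

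*Corollary 2.* For each $l\ge1$, choose a constant $\theta_l$ for which the bound in Theorem 1 is below $2^{-l-1}$. Apply the noise-free estimator to $Z$ with $N=\lfloor\theta_l\sqrt n\rfloor$, and call the result $\widehat\Psi_{n,l}$.

For fixed $l$, both $r(N)$ and $r(1/\operatorname{mesh}\mathcal T)$ are $O(r(\sqrt n))$. Passing through $\Psi_{\mathcal T}$, we obtain increasing constants $R_l$ such that, uniformly over the family and for all large $n$,
$$\mathbb P\big(\|\widehat\Psi_{n,l}-\Psi\|>R_l\,r(\sqrt n)\big)\le2^{-l}.$$
Let $l_n\to\infty$ so slowly that this holds for every $l\le l_n$.

Following Lepski [16], choose the least $\widehat l$ such that
$$\|\widehat\Psi_{n,\widehat l}-\widehat\Psi_{n,l}\|\le2R_l\,r(\sqrt n)\qquad\text{for all }\widehat l\le l\le l_n.$$
Fix $l$. With probability at least $1-2^{1-l}$, all estimators with index between $l$ and $l_n$ lie within their radii of $\Psi$. On that event $\widehat l\le l$, and
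$$\|\widehat\Psi_{n,\widehat l}-\Psi\|\le3R_l\,r(\sqrt n).$$
This proves the first claim. For the converse, repeat the argument with Theorem 2, large constants $\theta_l$, and $n=\lfloor(N/\theta_l)^2\rfloor$. ∎
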